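\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bW}{\mathbb W}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cY}{\mathcal Y}
\newcommand{\1}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\wick}[1]{{:}#1{:}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[The condensation temperature of the dilute lattice Bose gas]{Repulsion raises the condensation temperature of the dilute lattice Bose gas}
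\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the sign and, up to logarithms, the size of the interaction shift of the Bose--Einstein transition for the dilute Bose gas on $\Z^3$. The on-site repulsion is arbitrary, hard cores included, and the thermodynamic limit is taken first. We prove that the gas still condenses above the critical temperature of the ideal gas with the same density. The relative shift lies between $c\,\alpha|\log\alpha|^{-6}$ and $C\alpha|\log\alpha|^{1/2}$, where $\alpha=\fa\rho^{1/3}$, $\fa$ is the scattering length and $\rho$ is the density. The proof combines an $L^2$ infrared bound, obtained from two replicas without reflection positivity, with a second-order analysis of the classical field defined by the lower symbol of the Gibbs state.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

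An ideal Bose gas of density $\rho$ in three dimensions condenses below a temperature $T_0(\rho)$ of order $\rho^{2/3}$. Suppose that the particles repel each other with scattering length $\fa$, and that $\alpha=\fa\rho^{1/3}$ is small. The transition is then expected at
\begin{equation}\label{eq:prediction}
T_c=T_0\big(1+c_*\alpha+o(\alpha)\big),\qquad c_*>0 .
\end{equation}
Even the sign is not evident. Mean-field theory predicts no shift at fixed density, and the next orders of perturbation theory diverge in the infrared. Both signs and several powers of $\alpha$ have been proposed, see the surveys in~\cite{B01,SU}. Baym, Blaizot, Holzmann, Lalo\"e and Vautherin~\cite{B99,B01} traced the shift to the strongly coupled fluctuations of a classical $|\phi|^4$ field on the length scale $(\fa T)^{-1}$. Simulations of that field give $c_*\approx1.3$~\cite{AM,KPS}.

\medskip
\noindent\textbf{Classical field limits.} This picture is a principal physical motivation of Lewin, Nam and Rougerie~\cite{LNR}, who derived nonlinear Gibbs measures from Bose gases close to condensation; see also~\cite{FKSS}. The local $\Phi^4_3$ measure was later reached in~\cite{NZZ,Liang}. These theorems concern finite systems, with interactions of range much larger than the distance between particles. They do not locate the transition of the infinite gas. The effect of realistic interactions on the phase diagram is left open in~\cite[Appendix~B]{LNR}.

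\medskip
\noindent\textbf{Bounds on the transition.} For continuum gases, Seiringer and Ueltschi~\cite{SU} proved $T_c\le T_0(1+C\sqrt\alpha)$, and the constant was recently improved by Nam, Nguyen, Stuhl and Suhov~\cite{NNSS}. A positive linear shift has been proved within the Bogoliubov approximation~\cite{NRS}.

A lower bound on $T_c$ for the true Gibbs state requires a proof of condensation. Reflection positivity provides one for hard-core lattice bosons at half filling~\cite{DLS,KLS,ALSSY}. A renormalization group approach to weakly interacting lattice bosons is developed in~\cite{BFKT}. Condensation of dilute hard spheres at some positive temperature was obtained very recently in~\cite{OAI}. To our knowledge, the sign of the shift has not been established for any microscopic dilute gas.

\medskip
\noindent\textbf{Main result.} We consider bosons on $\Z^3$ with an on-site repulsion $U\in(0,\infty]$. This is the Bose--Hubbard model, and for $U=\infty$ it is the spin-$\frac12$ XY model in a magnetic field. For small $\rho$ we prove, with constants independent of $U$, that
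\begin{equation}\label{eq:intro-main}
\boxed{\;\frac{c\,\alpha}{|\log\alpha|^{6}}\;\le\;\frac{T_c-T_0}{T_0}\;\le\; C\,\alpha\,|\log\alpha|^{1/2}.\;}
\end{equation}
For this gas, the sign and the exponent in~\eqref{eq:prediction} are therefore correct. We do not remove the logarithms or identify $c_*$, and we do not treat continuum potentials.

\medskip
\noindent\textbf{Method of proof.} We take two independent copies of the gas and couple a gauge field to the current that converts one copy into the other. A loop representation shows that the response is diamagnetic. Since the copies are independent, this is a \emph{quadratic} inequality for the one-body Green function $G$. In suitable units it reads, roughly,
\[
\frac23\int |k|^2\,\widehat G(k)^2\,dk\le\varrho ,
\]
where $\varrho$ is the density. The critical ideal gas, with Green function $G_0$ and density $\varrho_0$, gives equality. Expanding the square around $G_0$, we find that the condensate density $\varrho_*$ satisfies
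\begin{equation}\label{eq:intro-key}
\boxed{\;\varrho_*\ \ge\ \frac14(\varrho-\varrho_0)+\frac12\int|k|^2\big(\widehat G-\widehat G_0\big)^2\,dk-\text{error}.\;}
\end{equation}
Thus a deviation from the ideal gas, of either sign and on any scale, lowers the critical density. We need not understand the strongly coupled scales. It suffices to exhibit a deviation on a slightly shorter scale, where perturbation theory can be justified. We do this for the lower symbol of the Gibbs state, the classical field also used in~\cite{LNR}.

Several ingredients have a history. The loops are of the kind introduced in~\cite{Toth,AN,Ueltschi}, built on Ginibre's path representation~\cite{Ginibre}. Two copies of the Bose--Hubbard model were used by Miyao~\cite{Miyao} to prove Griffiths inequalities, and related switching arguments for XY models appear in~\cite{EL,XY}. Diamagnetism of bosons goes back to~\cite{Simon}. We also prove a bosonic version of Newman's Gaussian inequality~\cite{Newman}, and our use of it is modelled on the construction of $\phi^4_3$ by Brydges, Fr\"ohlich and Sokal~\cite{BFS}. The quadratic inequality and its consequence~\eqref{eq:intro-key} appear to be new.

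\section{Setting and definitions}

\subsection{Quantum model}
Let $\Lambda=(\Z/L\Z)^3$ with $L\ge3$. Let $a_x^*,a_x$ be the bosonic creation and annihilation operators on $\Lambda$, and $\hat a_k=L^{-3/2}\sum_xe^{-ik\cdot x}a_x$. The Hamiltonian is
\[
\mathbb H=\sum_k\epsilon(k)\,\hat a_k^*\hat a_k+\frac U2\sum_xa_x^*a_x^*a_xa_x,\qquad \epsilon(k)=\sum_{j=1}^32(1-\cos k_j).
\]
For $U=\infty$, the semigroup $e^{-t\mathbb H}$ is defined as the limit $U\to\infty$. It is supported on configurations with at most one particle per site.

The solution of $(-2\Delta+U\1_0)\phi=0$ on $\Z^3$ that tends to $1$ at infinity behaves like $1-\fa/|x|$ (see~\cite{MNW}), with
\begin{equation}\label{eq:scat}
8\pi\fa=\Big(\frac1U+\frac W2\Big)^{-1},\qquad W=\int_{[-\pi,\pi]^3}\frac{dk}{(2\pi)^3\epsilon(k)} .
\end{equation}
In particular $\fa\asymp\min(U,1)$.

Let $\av{\cdot}_L$ be the Gibbs state of $\mathbb K=\mathbb H-\mu_L\mathcal N$ at temperature $T=1/\beta$, where $\mathcal N$ is the particle number, and let $Z=\Tr e^{-\beta\mathbb K}$. We use the density matrices, occupation numbers and Green function
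\[
\gamma_L^{(n)}(\mathbf x;\mathbf y)=\av{a^*_{x_1}\cdots a^*_{x_n}a_{y_1}\cdots a_{y_n}}_L,\qquad n_k=\av{\hat a_k^*\hat a_k}_L,
\]
\[
G_k(t)=Z^{-1}\Tr\big[e^{-(\beta-t)\mathbb K}\,\hat a_k\,e^{-t\mathbb K}\,\hat a_k^*\big],\qquad 0\le t\le\beta .
\]

\subsection{Condensation}
Given $\rho>0$ (with $\rho<1$ if $U=\infty$), we let $\mu_L$ be the unique chemical potential for which $\av{\mathcal N}_L=\rho L^3$. The gas \emph{condenses} if $\liminf_{L\to\infty}n_0/L^3>0$. The critical density of the ideal gas is
\[
\rho_0(T)=\int_{[-\pi,\pi]^3}\frac{dk}{(2\pi)^3}\,\frac1{e^{\epsilon(k)/T}-1},
\]
and $T_0(\rho)$ is the inverse function. The strength of the interaction at the thermal wavelength is measured by
\[
\boxed{g=8\pi\fa\sqrt T},\qquad\text{and we write }\ell=\log(1/g).
\]

\section{Main results}\label{sec:results}

\subsection{Location of the transition}

\begin{theorem}[\textbf{Critical density}]\label{thm:main}
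For every $\kappa\ge2$ there are $g_0,c,C>0$ with the following property. Let $U\in(0,\infty]$, $0<T\le1$, $g\le g_0$ and $0<\rho\le\kappa\rho_0(T)$. Put
\[
\rho_+=\rho_0(T)\big(1-c\,g\,\ell^{-6}\big),\qquad \rho_-=\rho_0(T)\big(1-C\,g\,\ell^{1/2}\big).
\]

\noindent\textup{(\textbf{1})} \underline{Condensation:} if $\rho\ge\rho_+$, then
\[
\liminf_{L\to\infty}\frac{n_0}{L^3}\ge\frac{\rho-\rho_+}5 .
\]

\noindent\textup{(\textbf{2})} \underline{Absence of condensation:} if $\rho\le\rho_-$, then $n_0/L^3\to0$, and every pointwise limit point of $x\mapsto\gamma^{(1)}_L(0;x)$ is summable on $\Z^3$.
\end{theorem}

\begin{corollary}[\textbf{Critical temperature}]\label{cor:Tc}
For every $\theta\in(0,1)$ there are $\rho_1,T_1,c,C>0$ such that the following holds for all $U\in(0,\infty]$ and $0<\rho\le\rho_1$, with $\alpha=\fa\rho^{1/3}$ and $T_0=T_0(\rho)$. The gas condenses if
\[
\theta\,T_0\le T\le T_0\big(1+c\,\alpha|\log\alpha|^{-6}\big),
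\]
and $n_0/L^3\to0$ if $T_0\big(1+C\alpha|\log\alpha|^{1/2}\big)\le T\le T_1$.
\end{corollary}

We add three comments.

\smallskip
\noindent\textbf{1.} The corollary is the precise meaning of~\eqref{eq:intro-main}, with $T_c$ the supremum of the temperatures $T\le T_1$ at which the gas condenses. We make no claim of monotonicity between the two bounds.

\smallskip
\noindent\textbf{2.} No smallness of $U$ is needed. The interaction is fixed, $L$ tends to infinity first, and only the gas parameter is small. At $T=T_0$ the ideal gas has no condensate, while the interacting gas has a condensate fraction of at least $c\,\alpha|\log\alpha|^{-6}$.

\smallskip
\noindent\textbf{3.} The proof of the next theorem uses the grand-canonical ensemble and the on-site form of the interaction in an essential way. This is why we do not cover continuum potentials.

\subsection{Two inequalities}
The following bounds require no small parameter.

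\begin{theorem}[\textbf{Replica inequalities}]\label{thm:replica}
For all $L\ge3$, $U\in(0,\infty]$, $\beta>0$ and every chemical potential, we have:

\smallskip
\noindent\textup{(\textbf{1})} \underline{Gaussian inequality:} with hats denoting omitted variables,
\begin{equation}\label{eq:newman0}
0\le\gamma_L^{(n)}(\mathbf x;\mathbf y)\le\sum_{j=1}^n\gamma_L^{(1)}(x_1;y_j)\,\gamma_L^{(n-1)}(\widehat{x_1};\widehat{y_j}).
\end{equation}

\noindent\textup{(\textbf{2})} \underline{$L^2$ infrared bound:} for $j=1,2,3$,
\begin{equation}\label{eq:IR0}
2\beta\sum_k\sin^2(k_j)\,G_k(\beta/2)^2\le\sum_k\cos(k_j)\,n_k .
\end{equation}
\end{theorem}

\section{Proof strategy}\label{sec:strategy}

From now on, except in Section~\ref{sec:replica}, the hypotheses of Theorem~\ref{thm:main} are in force. The constants $c,C$ and those implicit in $\lesssim$, $\asymp$, $O(\cdot)$ depend only on $\kappa$, and $g_0$ is as small as needed.

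\subsection{Thermal units}
Put $h=\sqrt T$, and measure lengths in units of $1/h$ and times in units of $\beta$. Space becomes $X=h\Z^3$, with $\int dx=h^3\sum_x$ and $\delta=h^{-3}\1_0$. The field operators are $h^{-3/2}a_{x/h}$. Momenta belong to the torus $\cB=(\R/2\pi h^{-1}\Z)^3$, and $dk$ includes the factor $(2\pi)^{-3}$. Products of translation-invariant operators are convolutions of their kernels.

Let $p_t$ be the heat kernel of $X$ and $P=p_1$. We use the standard random walk bounds (see e.g.~\cite{LL}), uniform in $h\le1$:
\begin{equation}\label{eq:heat}
|\nabla^jp_t(x)|\lesssim(t+h^2)^{-j/2}q_t(x),\qquad q_t(x):=(t+h^2)^{-3/2}e^{-c|x|/\sqrt{t+h^2}},
\end{equation}
for difference quotients of order $j\le4$, and $p_t(x)\gtrsim t^{-3/2}$ for $t\ge1$, $|x|\le\sqrt t$.

The free propagators are
\[
\Gamma_M=\sum_{n\ge0}e^{-nM^2}P^n=\delta+\gamma_M,\qquad G_0=p_{1/2}\Gamma_0,\qquad\varrho_0=\gamma_0(0)=h^{-3}\rho_0(T).
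\]
Summing the heat kernel bounds gives, for $0<M\lesssim1$,
\begin{equation}\label{eq:free}
\begin{gathered}
\gamma_0(x)\asymp\frac1{1+|x|},\qquad\gamma_M(x)\lesssim\frac1{(1+|x|)(1+M|x|)^3},\\
\|\gamma_0-\gamma_M\|_\infty=\gamma_0(0)-\gamma_M(0)\asymp M .
\end{gathered}
\end{equation}

\subsection{The infinite system}
We temporarily replace $\beta\mu_L$ by $\min(\beta\mu_L,1)$, which can only lower the density. Proposition~\ref{prop:SD} will show that this has no effect for large $L$.

By~\eqref{eq:newman0}, $\gamma^{(n)}_L\le n!\rho^n$. Moreover $G_k(t)$ is the Laplace transform of a positive measure, hence log-convex, so that
\begin{equation}\label{eq:logconvex}
G_k(\beta/2)^2\le G_k(t)G_k(\beta-t)\le n_k(1+n_k).
\end{equation}
Every sequence of sizes therefore has a subsequence along which all density matrices converge pointwise, as do the kernel of $G_k(\beta/2)$ and the number $\beta\mu_L$. We fix such a subsequence. In thermal units, we denote the limits of the one-body density matrix, of this kernel and of $\beta\mu_L$ by $\gamma(x)$, $G(x)$ and $\mu$. Put
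\[
d=\gamma(0)-\varrho_0,\qquad d_+=\max(d,0),\qquad s(k)=h^{-2}\sum_j\sin^2(hk_j).
\]

The Fourier transform $\widehat G$ is a finite positive measure on $\cB$. Sum~\eqref{eq:IR0} over $j$, test against continuous functions supported in $\{s>0\}$, and let $L\to\infty$. This shows that $\widehat G$ has a density on $\{s>0\}$, and that
\begin{equation}\label{eq:IR}
\frac23\int_{s>0}s\,\widehat G^2\,dk\le\gamma(he_1).
\end{equation}
Define
\[
\varrho_*=\widehat G(\{0\}),\qquad Q=\int_{s>0}s\,\big(\widehat G-\widehat G_0\big)^2dk .
\]
By~\eqref{eq:IR0} and Cauchy--Schwarz, the modes $0<|k|<\varepsilon$ carry a mass $O(\varepsilon^{1/2})$ for large $L$. Together with~\eqref{eq:logconvex}, this gives, along our subsequence,
\begin{equation}\label{eq:atom}
\varrho_*\le h^{-3}\liminf n_0/L^3 .
\end{equation}

\subsection{The two estimates}
The first estimate says that, unless the system is massive, it differs from the critical ideal gas at the thermal scale essentially by a constant.

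\begin{proposition}[\textbf{Dichotomy}]\label{prop:dich}
One of the following holds.
\begin{itemize}
\item[(a)] The function $\gamma$ is summable and $d<-g$.
\item[(b)] We have $d\ge-Cg\ell^{1/2}$ and, for all $x$,
\begin{equation}\label{eq:flat}
|\gamma(x)-\gamma_0(x)-d|+|G(x)-G_0(x)-d|\lesssim g^{1/3}(d_++g\ell)(1+|x|).
\end{equation}
\end{itemize}
\end{proposition}

The second estimate says that on longer scales the difference is not constant.

\begin{proposition}[\textbf{Deviation from the ideal gas}]\label{prop:Q}
If $-g\le d\le g\ell$, then $Q\gtrsim g\,\ell^{-6}$.
\end{proposition}

\subsection{Organization of the proofs}
Section~\ref{sec:replica} proves Theorem~\ref{thm:replica}. Section~\ref{sec:field} derives an approximate field equation, using the collision estimates of Appendix~\ref{app:kernels}. Propositions~\ref{prop:dich} and~\ref{prop:Q} are proved in Sections~\ref{sec:wick} and~\ref{sec:second}. They are combined with~\eqref{eq:IR} in Section~\ref{sec:conclusion}.

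\section{Two replicas}\label{sec:replica}

In this section we prove Theorem~\ref{thm:replica}, in the original units. We may assume $U<\infty$, since at fixed $L$ and chemical potential all quantities converge as $U\to\infty$.

\subsection{Loop representation}
Two independent copies of the gas form a Bose gas whose particles carry a colour in $\{1,2\}$, only equal colours interacting. Let $\sigma$ be the $2\times2$ matrix exchanging the colours, and let $B$ be the operator on $\mathbb C^2\otimes\mathbb C^2$ with entries
\[
B_{ij,i'j'}=\sigma_{ij}\,\sigma_{i'j'} .
\]
Thus $B/2$ projects on the symmetric state with two different colours. Two bosons on the same site are in a symmetric colour state. Hence, on symmetric wave functions, the doubled Hamiltonian equals
\begin{equation}\label{eq:doubled}
\sum_i(-\Delta_i-\mu_L)+U\sum_{i<j}\1(x_i=x_j)\Big(1-\frac12B^{(ij)}\Big).
\end{equation}

We expand the semigroup of~\eqref{eq:doubled} in powers of $B$, and apply the Feynman--Kac formula to the remaining terms. We then symmetrize and take the trace over all but $n$ particles. This represents the $n$-body density matrix of the doubled system, times $Z^2$, as an integral with respect to a \emph{positive measure that does not depend on the colours}.

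A configuration consists of paths, periodically glued in time except for $n$ starting points $x_i$ and $n$ end points $y_j$, together with finitely many marks at which two paths meet. The integrand is the number of colourings of the path segments which have the prescribed colours at the $x_i$ and $y_j$ and obey the following rule. At each mark, the two incoming colours differ and the two outgoing colours differ.

At each mark, join the two incoming segments to each other, and likewise the two outgoing ones. The configuration falls into loops and $n$ arcs, and the arcs define a pairing $\pi$ of the $2n$ end points. Along a loop or an arc, the colour changes exactly when the direction of time is reversed. Each loop has an even number of reversals, hence two colourings. The ends of an arc have equal colours if it joins an $x_i$ to a $y_j$, and different colours otherwise.

Consequently there are weights $w(\pi)\ge0$, independent of the colours, such that the doubled density matrix is the sum of $w(\pi)$ over all pairings compatible with the prescribed colours.

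\subsection{Proof of the Gaussian inequality}
If all end points have colour $1$, the doubled density matrix is $\gamma_L^{(n)}(\mathbf x;\mathbf y)$. The compatible pairings are those that match every $x_i$ with some $y_j$. Such a pairing remains compatible if $x_1$ and its partner $y_j$ are given colour $2$. For this new colouring, the doubled density matrix is the $j$-th term on the right of~\eqref{eq:newman0}, by independence. Summing over $j$ proves~\eqref{eq:newman0}.

\subsection{Proof of the infrared bound}
In~\eqref{eq:doubled}, multiply the amplitude of each jump in the direction $\pm e_1$ by the colour matrix $e^{\pm i\vartheta\sigma}$. Let $\mathcal Z(\vartheta)$ be the resulting partition function.

In the representation above with $n=0$, the colour sum along a loop becomes the trace of a product of matrices. There is a factor $e^{\pm i\vartheta\sigma}$ for each such jump and a factor $\sigma$ for each reversal. These matrices are symmetric, so the direction of traversal is irrelevant, and they commute. The number of reversals is even, so the trace is $2\cos(\vartheta m)$ for some integer $m$. The measure being positive, we obtain
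\[
\mathcal Z(\vartheta)=\mathcal Z(-\vartheta)\le\mathcal Z(0),\qquad\text{and hence}\qquad\mathcal Z''(0)\le0 .
\]

Let $\hat a_k,\hat b_k$ be the operators of the two copies. The Hamiltonian is perturbed by $\vartheta\mathcal J+\frac{\vartheta^2}2\mathcal D+O(\vartheta^3\mathcal N)$, where
\[
\mathcal J=-2\sum_k\sin(k_1)\big(\hat a_k^*\hat b_k+\hat b_k^*\hat a_k\big),\qquad
\mathcal D=2\sum_k\cos(k_1)\big(\hat a_k^*\hat a_k+\hat b_k^*\hat b_k\big).
\]
The perturbation is analytic and bounded by a multiple of the particle number, which has all exponential moments. We may therefore apply Duhamel's formula. The copies are independent, and each conserves momentum and particle number, so
\[
\frac{\mathcal Z''(0)}{\beta\mathcal Z(0)}=8\sum_k\sin^2(k_1)\int_0^\beta G_k(t)G_k(\beta-t)\,dt-4\sum_k\cos(k_1)\,n_k .
\]
Now~\eqref{eq:IR0} follows from the first inequality in~\eqref{eq:logconvex}. \qed

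\section{The classical field and its equation}\label{sec:field}

\subsection{Lower symbol}
Let $F$ be a monomial in commuting variables $u_x,\bar u_x$, $x\in X$. Let $\av F$ be the limiting expectation of the corresponding product of field operators, with all annihilation operators on the \emph{left}. In finite volume these are the moments of the lower symbol, or Husimi function, of the Gibbs state. They are nonnegative and invariant under $u\leftrightarrow\bar u$. Put
\[
\Gamma=\delta+\gamma,\qquad\Gamma^{(n)}(\mathbf x;\mathbf y)=\av{\bar u_{x_1}\cdots\bar u_{x_n}u_{y_1}\cdots u_{y_n}},
\]
so that $\Gamma^{(1)}(x;y)=\Gamma(x-y)$.

Let $\partial_y$ and $\bar\partial_y$ be the functional derivatives in $u_y$ and $\bar u_y$. Normal ordering is implemented by $\mathcal O=\exp(\int\partial_y\bar\partial_y\,dy)$. This map preserves nonnegative coefficients and satisfies $\mathcal O(\bar u_xF)=(\bar u_x+\partial_x)\mathcal OF$. Hence~\eqref{eq:newman0} gives
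\begin{equation}\label{eq:newman}
\av{\bar u_xF}\le\int\Gamma(x-y)\av{\partial_yF}\,dy ,
\end{equation}
and likewise with $u$ and $\bar u$ exchanged. In particular, $\Gamma^{(n)}$ is bounded by the permanent of the matrix $(\Gamma(x_i-y_j))$.

\subsection{Vertices and power counting}
Let $\zeta(x)=1+(h+|x|)^{-1}$, which is locally square integrable uniformly in $h$. For $n\le3$ and a small fixed $c>0$, put
\[
V_n(\mathbf x;\mathbf y)=e^{-c\diam\{\mathbf x,\mathbf y\}}\sum_{\mathcal T}\prod_{ij\in\mathcal T}\zeta(x_i-x_j)\,\zeta(y_i-y_j),
\]
where $\mathcal T$ runs over the trees on $\{1,\dots,n\}$. A \emph{vertex} is a kernel bounded by a multiple of some $V_n$.

Let $\bW^\tau_{yx}$ be the measure on paths from $y$ to $x$ in time $\tau$, with total mass $p_\tau(x-y)$. For two paths put
\[
f(\omega,\omega')=1-\exp\Big(-Uh\int\delta\big(\omega(t)-\omega'(t)\big)\,dt\Big),
\]
the integral being over their common time interval. For $\tau\in\{\frac12,1\}$, define the point-like vertex
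\[
K^\tau(x,x';y,y')=g\int_0^\tau dt\int dz\;p_{\tau-t}(x-z)\,p_{1-t}(x'-z)\,p_t(z-y)\,p_t(z-y'),
\]
and put $K=K^1$. The next lemma is proved in Appendix~\ref{app:kernels}.

\begin{lemma}[\textbf{Collisions}]\label{lem:kernels}
For $\tau,\tau_1,\tau_2,\tau_3\in\{\frac12,1\}$ we have $K^\tau\lesssim gV_2$ and
\begin{gather}
\Big|\iint f\,d\bW^\tau_{yx}\,d\bW^1_{y'x'}-K^\tau(x,x';y,y')\Big|\lesssim g^2V_2(x,x';y,y'),\label{eq:two}\\
\iiint f(\omega_1,\omega_2)f(\omega_1,\omega_3)\prod_{i=1}^3\bW^{\tau_i}_{y_ix_i}(d\omega_i)\lesssim g^2V_3(\mathbf x;\mathbf y).\label{eq:three}
\end{gather}
\end{lemma}

We now explain how diagrams built from vertices are estimated. Partition $X$ into congruent cubes with side in $[1,2]$. For a kernel $\Phi(\mathbf x;\mathbf y)$, let $[\Phi](\mathbf x;\mathbf y)$ be the $L^2$ operator norm of $|\Phi|$ restricted to the cubes containing these points. For example $[\delta]\le1$. A positive function is \emph{moderate} if shifting one argument by $z$ changes it at most by a factor $C(1+|z|)^C$.

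A \emph{diagram} is a product of vertices and of kernels $\Phi_i$, in which some variables of the $\Phi_i$ are identified with vertex variables and integrated. One of the two groups of variables of each vertex is attached only to first ($\bar u$-type) arguments of the $\Phi_i$, and the other group only to second ($u$-type) arguments. A vertex variable left free counts as an argument of the type opposite to those fed by its group. All diagrams below have this form and a bounded size.

\begin{lemma}[\textbf{Power counting}]\label{lem:power}
Suppose that each $[\Phi_i]$ has a moderate majorant. The norm $[\,\cdot\,]$ of a diagram is then bounded by a constant times the coarse diagram obtained as follows. Replace each $\Phi_i$ by its majorant, and shrink each vertex to a point. This point is integrated over if the vertex has no free variable, and is placed at the free variable otherwise. A vertex with two free variables $x,y$ gives an extra factor $e^{-c|x-y|}$.

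If the only free variables are two vertex variables, one of each type, the bound holds pointwise.
\end{lemma}

\begin{proof}
Restrict every variable to a cube. There each $V_n$ is bounded by $e^{-c\diam}$ times a finite sum of products $v(\mathbf x)v'(\mathbf y)$. Integrating out the leaves of the trees shows that $\|v\|_2,\|v'\|_2\lesssim1$, also when one variable in each group is frozen.

Attach an identity kernel to each free vertex variable, and test the diagram against two unit vectors. The result is bounded by a matrix element of $\bigotimes_i|\Phi_i|$, tensored with the identities, between two vectors of bounded norm. It is thus at most $C\prod_i[\Phi_i]$ times the exponential factors. For the pointwise bound, freeze the two variables instead of testing. Finally sum over the cubes. The exponential factors absorb the polynomial cost of moving the variables of each vertex to a single point.
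\end{proof}

\subsection{Field equation}
Define
\begin{align*}
\cK^\tau_x&=\int K^\tau(x,x';y,y')\,\bar u_{x'}u_yu_{y'},\\
\cR_x&=\sum_{n=1}^3\int V_n(x,x_2,\dots,x_n;\mathbf y)\,\bar u_{x_2}\cdots\bar u_{x_n}u_{y_1}\cdots u_{y_n}.
\end{align*}
Here and below, an integral without differentials is over all dummy variables. Let $\varrho_1=(P\Gamma)(0)\lesssim1$. By the semigroup property, contracting $\bar u_{x'}$ with $u_y$ or with $u_{y'}$ in $\cK_x^\tau$ gives $g\tau\varrho_1(p_\tau u)_x$. We therefore set
\[
\wick{\cK^\tau_x}=\cK^\tau_x-2g\tau\varrho_1(p_\tau u)_x,\qquad m^2=2g\varrho_1-\mu\in\R .
\]

\begin{proposition}[\textbf{Approximate field equation}]\label{prop:SD}
If $\mu\le-g$, then alternative \textup{(a)} of Proposition~\ref{prop:dich} holds. Otherwise $|\mu|\lesssim g$ and $m^2\ge-Cg^2$, and for every monomial $F$,
\begin{align}
\av{u_xF}&=\av{\bar\partial_xF}+e^{-m^2}\av{(Pu)_xF}-\av{\wick{\cK^1_x}F}+O(g^2)\av{\cR_xF},\label{eq:SD}\\
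G(x)&=e^{-m^2/2}(p_{1/2}\Gamma)(x)-\av{\wick{\cK^{1/2}_x}\bar u_0}+O(g^2)\av{\cR_x\bar u_0}.\label{eq:SDhalf}
\end{align}
\end{proposition}

\begin{proof}
\textbf{Step 1: Finite volume.} Let $\lambda(d\omega)=e^\mu\iint\bar u_xu_y\,\bW^1_{yx}(d\omega)\,dx\,dy$, and consider the power series
\[
\Xi=\sum_{n\ge0}\frac1{n!}\int\prod_{i<j}\big(1-f(\omega_i,\omega_j)\big)\prod_{i=1}^n\lambda(d\omega_i).
\]
Let $\Xi_\omega$ be the same series with the additional factor $\prod_i(1-f(\omega,\omega_i))$. By the Feynman--Kac formula, $\Xi$ is the expectation of $e^{-\beta\mathbb K}$ in an unnormalized coherent state. Hence $Z\av F=\mathbb E[F\,\Xi]$, where $\mathbb E$ is the complex white noise expectation, taken term by term. Monomials have nonnegative expectation, so inequalities between coefficients imply inequalities between expectations. The quantity
\[
Z^{-1}e^{\tau\mu}\int dy\int\bW^\tau_{yx}(d\omega)\;\mathbb E\big[F\,u_y\,\Xi_\omega\big]
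\]
equals $\av{u_xF}-\av{\bar\partial_xF}$ for $\tau=1$, by Gaussian integration by parts. For $\tau=\frac12$ and $F=\bar u_0$ it equals $G(x)$, again by the Feynman--Kac formula.

For $f_i\in[0,1]$ we have $0\le\prod_i(1-f_i)-1+\sum_if_i\le\sum_{i<j}f_if_j$. In the linear term we also remove the interaction of the selected path with the others, using $0\le1-\prod_i(1-f_i)\le\sum_if_i$. This gives, coefficient by coefficient, $\Xi_\omega\le\Xi$ and
\begin{multline}\label{eq:bonf}
0\le\Xi_\omega-\Xi\Big(1-\int f(\omega,\omega')\lambda(d\omega')\Big)\\
\le\Xi\iint f(\omega,\omega')\big(f(\omega,\omega'')+f(\omega',\omega'')\big)\lambda(d\omega')\lambda(d\omega'').
\end{multline}
The resulting inequalities between moments pass to the limit $L\to\infty$. Indeed, the moments are bounded. For fixed $x$ the kernels converge in $L^1$, because paths with diameter of order $L$ have super-exponentially small weight.

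\smallskip
\noindent\textbf{Step 2: The chemical potential.} From $\Xi_\omega\le\Xi$ we get $\Gamma\le\delta+e^\mu P\Gamma$. If $\mu\le-g$, iteration gives $\gamma\le\gamma_{\sqrt g}$, and (a) follows from~\eqref{eq:free}.

Now suppose that, for some $\theta,\eta>0$,
\begin{equation}\label{eq:super}
\Gamma\ge\theta P\Gamma-\eta\,e^{-c|\cdot|}*\Gamma .
\end{equation}
Integrating against $(1+\varepsilon|x|)^{-4}$ and letting $\varepsilon\to0$ shows that $\theta\le1+C\eta$.

Use the lower bound in~\eqref{eq:bonf} with $F=\bar u_0$, then~\eqref{eq:newman} and Lemmas~\ref{lem:kernels} and~\ref{lem:power} with $[\Gamma]\lesssim1$. Since $\mu\le1$, we obtain~\eqref{eq:super} with $\theta=e^\mu$ and $\eta=Cg$. Thus $\mu\lesssim g$. In particular, the truncation of $\beta\mu_L$ was inactive.

\smallskip
\noindent\textbf{Step 3: The equations.} For $|\mu|\lesssim g$ we have $e^{\tau\mu}-2g\tau\varrho_1=e^{-\tau m^2}+O(g^2)$ and $e^{(1+\tau)\mu}=1+O(g)$. So~\eqref{eq:SD} and~\eqref{eq:SDhalf} follow from~\eqref{eq:bonf} and Lemma~\ref{lem:kernels}.

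By~\eqref{eq:newman} and Lemma~\ref{lem:power},
\begin{equation}\label{eq:R1}
\av{\wick{\cK_x^1}\bar u_0}\le0,\qquad\av{\cR_x\bar u_0}\lesssim\big(e^{-c|\cdot|}*\Gamma\big)(x).
\end{equation}
Hence~\eqref{eq:super} holds with $\theta=e^{-m^2}$ and $\eta=Cg^2$, which gives $m^2\ge-Cg^2$.
\end{proof}

In Sections~\ref{sec:wick} and~\ref{sec:second} we assume $\mu>-g$. The conjugate of~\eqref{eq:SD} holds as well, with the conjugate polynomials $\bar\cK_x=\bar\cK^1_x$ and $\bar\cR_x$.

\section{Deviations from Wick's rule}\label{sec:wick}

Let $m_+=\sqrt{\max(m^2,0)}$ and
\[
D=\|\gamma-\gamma_0\|_\infty,\qquad M=D+m_++g\ell\lesssim1 .
\]
We do not yet know that $M$ is small. Introduce the moderate functions
\[
\Theta(x)=\frac1{1+|x|}+M,\qquad E(x)=\frac1{(1+|x|)(1+M|x|)^3}.
\]
By~\eqref{eq:free} we have $\gamma\lesssim\Theta$, $[\Gamma]\lesssim\Theta$ and $[\Gamma_M]\lesssim E$. Hence $[\Gamma^{(n)}]\lesssim\per\Theta(x_i-y_j)$. We shall use the elementary bounds
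\begin{gather}
\Theta(a-w)\Theta(w-b)\lesssim\Theta(a-b)\big(\Theta(a-w)+\Theta(w-b)\big)\lesssim\Theta(a-b),\label{eq:3G}\\
\int E(w)\Theta(w-a)\,dw\lesssim\frac1M,\qquad\int E(w)\Theta(w-a)\Theta(w-b)\,dw\lesssim\ell .\label{eq:ints}
\end{gather}
The first holds because one of $|a-w|$, $|w-b|$ is at least $|a-b|/2$. For~\eqref{eq:ints}, Cauchy--Schwarz and monotonicity reduce the claim to $a=b=0$, where it is a radial integration.

\subsection{The defect in the Gaussian inequality}
Define
\[
N^{(n)}(\mathbf x;\mathbf y)=\sum_j\Gamma(x_1-y_j)\,\Gamma^{(n-1)}(\widehat{x_1};\widehat{y_j})-\Gamma^{(n)}(\mathbf x;\mathbf y)\ \ge0 .
\]
Let $\per_{1j}\Theta$ be the permanent of $(\Theta(x_i-y_{j'}))$ with row $1$ and column $j$ deleted.

\begin{lemma}[\textbf{Defects}]\label{lem:defect}
For $n=2,3$ we have $[N^{(n)}]\lesssim M\sum_j\per_{1j}\Theta$.
\end{lemma}

By symmetry, the same bound holds for the defect obtained by singling out any other variable.

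\begin{proof}
Let $F=\bar u_{x_2}\cdots\bar u_{x_n}u_{y_1}\cdots u_{y_n}$. Applying~\eqref{eq:newman} to the single factor $u$ in $\bar\cK_w$ gives
\[
\av{\wick{\bar\cK_w}F}\le\cY_w:=\sum_{i\ge2}\int K(w,w';v,v')\,\Gamma(w'-x_i)\,\av{\bar u_v\bar u_{v'}F/\bar u_{x_i}} .
\]
Since $m^2\le M^2$, the conjugate of~\eqref{eq:SD} yields, in the variable $w$,
\[
(1-e^{-M^2}P)\av{\bar u_wF}\ge\av{\partial_wF}-\cY_w-Cg^2\av{\bar\cR_wF}.
\]
Apply the positive kernel $\Gamma_M$ and use $|\gamma-\gamma_M|\lesssim M$. We obtain
\begin{equation}\label{eq:Nexplicit}
N^{(n)}\lesssim M\sum_j\Gamma^{(n-1)}(\widehat{x_1};\widehat{y_j})+\int\Gamma_M(x_1-w)\big(\cY_w+g^2\av{\bar\cR_wF}\big)\,dw .
\end{equation}
The first sum obeys the claimed bound.

In a coarse diagram for the term with $\cY_w$, the vertex is joined to $x_1$, to some $x_i$, and to two points $y_j,y_{j'}$. The remaining points are paired among themselves. By~\eqref{eq:3G} and~\eqref{eq:ints},
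\[
g\int E(x_1-w)\Theta(w-y_j)\,\Theta(x_i-w)\Theta(w-y_{j'})\,dw\lesssim g\ell\,\Theta(x_i-y_{j'}),
\]
and $g\ell\le M$.

In a pairing of $\bar\cR_wF$, the point $w$ is joined to one more $y$ than $x$. Repeated use of~\eqref{eq:3G} therefore gives
\begin{equation}\label{eq:Rbound}
[\av{\bar\cR_wF}]\lesssim\sum_j\Theta(w-y_j)\per_{1j}\Theta .
\end{equation}
Integration against $g^2E(x_1-w)$ produces the factor $g^2/M\le M$.
\end{proof}

\begin{lemma}[\textbf{Two-point functions}]\label{lem:two}
There is a kernel $J\ge0$ with $\|J\|_1\lesssim gM$, $J\lesssim gM\Theta$ and $J\Gamma\lesssim gM\Theta$, such that
\begin{equation}\label{eq:L1}
\big|\gamma-e^{-m^2}P\Gamma\big|+\big|G-e^{-m^2/2}p_{1/2}\Gamma\big|\le J\Gamma .
\end{equation}
\end{lemma}

\begin{proof}
Use~\eqref{eq:SD} with $F=\bar u_0$, and~\eqref{eq:SDhalf}. The remainders are covered by~\eqref{eq:R1}, and
\begin{equation}\label{eq:KN}
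-\av{\wick{\cK^\tau_x}\bar u_b}=\int K^\tau(x,x';y,y')\,N^{(2)}(x',b;y,y').
\end{equation}
Insert~\eqref{eq:Nexplicit} with $b=0$. In the term containing $\bar\cR_w$, contract $\bar u_0$ by means of~\eqref{eq:newman}. Every term now contains exactly one line $\Gamma$ joining $0$ to a vertex variable. Amputating that line defines $J$, and the pointwise part of Lemma~\ref{lem:power} bounds it.

If the line is attached to the vertex at $x$, the contribution is at most $C(g^2+gM+g^3/M)e^{-c|x|}$. If it is attached to the vertex at $w$, the two vertices are joined by $\Gamma_M$ and by two lines $\Gamma$. Hence
\[
J\lesssim gMe^{-c|\cdot|}+g^2E\,\Theta^2 .
\]
The stated properties follow from~\eqref{eq:3G},~\eqref{eq:ints} and $g\ell\le M$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:dich}}
Since $\gamma\le\gamma_0+D$, we have for $0<\nu\lesssim1$
\begin{equation}\label{eq:resolv}
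\|\Gamma_\nu J\Gamma\|_\infty\le\|J\|_\infty+\|J\|_1\|\gamma_\nu+\gamma+\gamma_\nu*\gamma\|_\infty\lesssim\frac{gM}{\nu^2}\,(\nu+D).
\end{equation}
Let $A$ be a large constant.

\smallskip
\noindent\textbf{Case 1: $m^2\ge AgM$.} Then $e^{-m^2}+\|J\|_1<1$. Iterating the inequality $\Gamma\le\delta+(e^{-m^2}P+J)\Gamma$ shows that $\gamma$ is summable.

By~\eqref{eq:L1} and~\eqref{eq:resolv}, $\|\gamma-\gamma_m\|_\infty\le CA^{-1}(m+D)$. With~\eqref{eq:free}, this gives first $D\lesssim m$ and then $d\le-cm$. As $m\ge g\ell^{1/2}$, alternative (a) holds.

\smallskip
\noindent\textbf{Case 2: $m^2<AgM=:\nu^2$.} By~\eqref{eq:L1} and~\eqref{eq:resolv},
\[
\gamma=\gamma_\nu+\Phi+\mathrm{Err},\qquad\Phi=(e^{-m^2}-e^{-\nu^2})\,\Gamma_\nu P\Gamma,\qquad\|\mathrm{Err}\|_\infty\le CA^{-1}(\nu+D).
\]
The function $\Phi$ is nonnegative and positive definite. Hence
\[
0\le\Phi\le\Phi(0)\le d+C\nu+\|\mathrm{Err}\|_\infty .
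\]
For large $A$ it follows that $D\le2d_++C\nu$. So $M\le2d_++C\sqrt{gM}+g\ell$, and therefore
\begin{equation}\label{eq:Mbound}
M\lesssim d_++g\ell,\qquad|m^2|\lesssim gM .
\end{equation}
If $d<0$, then $|d|\le D\lesssim\nu\lesssim g\ell^{1/2}$.

It remains to prove~\eqref{eq:flat}. Subtracting the identities $\gamma_0=P\Gamma_0$ and $G_0=p_{1/2}\Gamma_0$ from~\eqref{eq:L1}, we find, uniformly on $X$,
\begin{equation}\label{eq:harm}
\gamma-\gamma_0=P(\gamma-\gamma_0)+O(gM),\qquad G-G_0=p_{1/2}(\gamma-\gamma_0)+O(gM).
\end{equation}
Iterate the first relation $n$ times. By~\eqref{eq:heat}, $\|p_{n+t}(\cdot+x)-p_n\|_1\lesssim(1+|x|)n^{-1/2}$ for $t\in\{0,\frac12\}$. The left side of~\eqref{eq:flat} is therefore at most
\[
CngM+CD(1+|x|)\,n^{-1/2}.
\]
The choice $n=\lceil g^{-2/3}\rceil$ gives alternative (b). \qed

\section{The second-order self-energy}\label{sec:second}

We now assume $-g\le d\le g\ell$. Then we are in Case~2 above, so
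\begin{equation}\label{eq:window}
M\asymp g\ell,\qquad|m^2|\lesssim g^2\ell .
\end{equation}
We shall see that the effective mass depends logarithmically on the scale. It therefore cannot be small on all scales.

\subsection{Dyson equation}
Define the nonnegative kernel
\[
S(x-w')=2\int K(x,x';y,y')\,\Gamma_M(x'-w)\,K(w,w';v,v')\,\Gamma(v-y)\,\Gamma(v'-y').
\]
By Lemma~\ref{lem:power}, $S\lesssim g^2E\,\Theta^2$.

For a lower bound, note that $K$ has total mass $g$ when any one variable is fixed. Since $K\lesssim gV_2$, half of this mass comes from configurations of bounded diameter. Moreover $\gamma(z),\gamma_M(z)\gtrsim(1+|z|)^{-1}$ for $|z|\le c/M$, by~\eqref{eq:free}. Hence
\begin{equation}\label{eq:S}
S(z)\lesssim\frac{g^2}{(1+|z|)^3},\qquad\|S\|_1\lesssim g^2\ell,\qquad S(z)\gtrsim\frac{g^2}{|z|^3}\quad\text{for }C\le|z|\le\frac cM .
\end{equation}

\begin{lemma}[\textbf{Dyson equation}]\label{lem:dyson}
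We have
\[
\big[(1-e^{-m^2}P)\Gamma-\delta-S\Gamma\big](x-b)\lesssim g^2\Big(\frac1{1+|x-b|}+g\ell^2\Big).
\]
\end{lemma}

\begin{proof}
By~\eqref{eq:SD} and~\eqref{eq:R1}, $(1-e^{-m^2}P)\Gamma-\delta$ equals the expression~\eqref{eq:KN} with $\tau=1$, up to $O(g^2\Theta)$. We must therefore compute
\[
N(w,b;y,y'):=N^{(2)}(w,b;y,y')=\Gamma(w-y)\Gamma(b-y')+\Gamma(w-y')\Gamma(b-y)-\av{\bar u_wF},
\]
where $F=\bar u_bu_yu_{y'}$.

\smallskip
\noindent\textbf{Step 1: An equation for $N$.} Let $\widetilde N$ be the defect in~\eqref{eq:newman} when $u_{w'}$ is contracted in $\av{u_{w'}\bar u_v\bar u_{v'}F}$. Then
\[
\av{\wick{\bar\cK_w}F}=\int K(w,w';v,v')\big(\Gamma(w'-b)\,\Gamma^{(2)}(v,v';y,y')-\widetilde N\big).
\]
Express $\Gamma^{(2)}$ in terms of $\Gamma$ and $N^{(2)}$. Apply $1-e^{-m^2}P$ to $N$ in the variable $w$, using~\eqref{eq:L1} for the first two terms and the conjugate of~\eqref{eq:SD} for the third. The delta functions cancel, and we are left with
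\begin{equation}\label{eq:Neq}
(1-e^{-m^2}P)N=2\int K(w,w';v,v')\,\Gamma(w'-b)\,\Gamma(v-y)\,\Gamma(v'-y')+\cE .
\end{equation}

The error $\cE$ has four parts. The variables $y,y'$ will be integrated against the vertex at $x$, so by moderation it suffices to record the majorants of $[\,\cdot\,]$ at $y=y'=x$. Up to constants they are
\[
\begin{array}{ll}
gM\,\Theta(w-x)\Theta(x-b)&\text{for the error in \eqref{eq:L1}},\\[2pt]
g^2\,\Theta(w-x)\Theta(x-b)&\text{for }g^2\av{\bar\cR_wF},\text{ by \eqref{eq:Rbound}},\\[2pt]
gM\,\Theta(w-b)\Theta(w-x)&\text{for the term with }N^{(2)}(v,v';y,y'),\\[2pt]
gM\,\Theta(w-x)\big(\Theta(x-b)+\Theta(w-x)\big)&\text{for the term with }\widetilde N.
\end{array}
\]
The last two lines use Lemma~\ref{lem:defect}.

\smallskip
\noindent\textbf{Step 2: Inversion.} Replace $m^2$ by $M^2$ on the left of~\eqref{eq:Neq}. This adds the term $O(M^2)PN$ on the right. The kernel $N$ is symmetric in $w$ and $b$. So Lemma~\ref{lem:defect}, with $b$ singled out, gives $[N]\lesssim M\Theta(w-x)$.

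Now apply $\Gamma_M$ and insert the result in~\eqref{eq:KN}. The main term of~\eqref{eq:Neq} produces exactly $(S\Gamma)(x-b)$. By Lemma~\ref{lem:power} and~\eqref{eq:ints}, the rest is bounded by a constant times
\begin{multline*}
g\int E(x-w)\,\Theta(w-x)\Big(gM\big(\Theta(x-b)+\Theta(w-b)+\Theta(w-x)\big)+M^3\Big)dw\\
\lesssim g^2\,\Theta(x-b)+g^2M\ell+gM^2 .
\end{multline*}
The lemma follows from~\eqref{eq:window}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:Q}}
Fix a smooth, compactly supported function $\chi\ge0$ on $\R^3$ with $\chi(0)>0$, and let $\mathsf B$ be the cube of our partition containing the origin. For $\ell\le r\le(g\ell^2)^{-1}$, let $\chi_r$ be the multiple of $\chi(\cdot/r)*\1_{\mathsf B}$ normalized by $\int\chi_r\Gamma_0\,dx=1$. It is supported in $\{|x|\lesssim r\}$, and $|\nabla^j\chi_r|\lesssim r^{-2-j}$ for $j\le4$. Put
\[
I(r)=\int\chi_r\,(1-P)(\gamma-\gamma_0)\,dx=\int\chi_r\,\big((1-P)\Gamma-\delta\big)\,dx .
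\]

\smallskip
\noindent\textbf{Step 1: $I(r)$ is not always small.} Thanks to the convolution with $\1_{\mathsf B}$, the error in Lemma~\ref{lem:dyson} can be tested against $\chi_r$. It contributes $O(g^2(1+rg\ell^2))=O(g^2)$. Thus
\[
I(r)=(e^{-m^2}-1)\int\chi_r\,P\Gamma\,dx+\int\chi_r\,S\Gamma\,dx+O(g^2).
\]
Replacing $\Gamma$ by $\Gamma_0$ costs at most $C(|m^2|+\|S\|_1)Dr\lesssim g^2$.

The function $F_r(z)=\int\chi_r(x)\Gamma_0(x-z)\,dx$ satisfies $|F_r(z)-1|\lesssim|z|/r$ and $F_r(z)\lesssim r/(r+|z|)$. Using~\eqref{eq:S} and $|m^2|/r\lesssim g^2$, we conclude that
\[
I(r)=e^{-m^2}-1+\int_{|z|\le r}S(z)\,dz+O(g^2).
\]
Take $r_2=(g\ell^2)^{-1}$ and $r_1=r_2/A'$, with $A'$ a large constant. The unknown mass cancels in the difference, and by~\eqref{eq:S},
\[
I(r_2)-I(r_1)\ge(c\log A'-C)\,g^2\ge2g^2 .
\]
Hence $|I(r)|\ge g^2$ for some $r\in\{r_1,r_2\}$.

\smallskip
\noindent\textbf{Step 2: $I(r)$ is controlled by $Q$.} By~\eqref{eq:harm}, $\gamma-\gamma_0=p_{1/2}(G-G_0)+O(gM)$. Also $\|(1-P)\chi_r\|_1\lesssim1/r$. Therefore
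\[
|I(r)|\le\int_\cB|\widehat\chi_r|\,(1-\widehat P)\,d\big|\widehat G-\widehat G_0\big|+CgM/r .
\]
On $\{|k|\le1\}$ we have $1-\widehat P\lesssim s$. By Cauchy--Schwarz, this region contributes at most $C\|\nabla\chi_r\|_2Q^{1/2}\lesssim r^{-3/2}Q^{1/2}$.

On $\{|k|>1\}$ we have $|\widehat\chi_r|\lesssim\|\Delta^2\chi_r\|_1\lesssim r^{-3}$, and the total mass $G(0)+G_0(0)$ is bounded, by~\eqref{eq:harm}. Both $r^{-3}$ and $gM/r$ are much smaller than $g^2$. So $g^2\lesssim r^{-3/2}Q^{1/2}$, which gives $Q\gtrsim g^4r^3\gtrsim g\ell^{-6}$. \qed

\section{Conclusion of the proofs}\label{sec:conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It is enough to prove both assertions along the subsequence fixed in Section~\ref{sec:strategy}. Recall that $\varrho_0\asymp1$ and $d=h^{-3}(\rho-\rho_0(T))$.

If $\rho\le\rho_-$ and the constant in $\rho_-$ is large, alternative (b) of Proposition~\ref{prop:dich} is excluded. So $\gamma$ is summable, and its Fourier transform has no atom at $0$. This Fourier transform is the weak limit of the momentum distributions, hence $n_0/L^3\to0$. This proves (2).

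Now let $\rho\ge\rho_+$. Then $d\ge-g$, and alternative (b) holds.

\smallskip
\noindent\textbf{Step 1: The ideal gas gives equality.} Put $\epsilon_j=2h^{-2}(1-\cos hk_j)$, $\epsilon_h=\sum_j\epsilon_j$ and $n^0=(e^{\epsilon_h}-1)^{-1}$. Then $\widehat G_0^2=n^0(1+n^0)$ and $\partial_{k_j}n^0=-2h^{-1}\sin(hk_j)\,\widehat G_0^2$. Integration by parts gives
\begin{equation}\label{eq:freeeq}
\frac23\int s\,\widehat G_0^2\,dk=\gamma_0(he_1).
\end{equation}

\smallskip
\noindent\textbf{Step 2: The cross term.} Define $\varphi$ by $\widehat\varphi=s\,\widehat G_0$. The function $\widehat\varphi$ is continuous, equals $1$ at $k=0$, and vanishes at the other zeros of $s$. We have
\[
s=\epsilon_h-\frac{h^2}4\sum_j\epsilon_j^2,\qquad\epsilon_h=1-e^{-\epsilon_h}+\epsilon_h^2\int_0^1(1-t)e^{-t\epsilon_h}dt .
\]
With $\Delta_j$ the second difference quotient in direction $j$, it follows that
\[
\varphi=p_{1/2}+\Delta^2\int_0^1(1-t)\,p_tG_0\,dt-\frac{h^2}4\sum_j\Delta_j^2G_0 .
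\]
Since $G_0=\sum_{n\ge0}p_{n+1/2}$, the bound~\eqref{eq:heat} gives $|\varphi(x)|\lesssim(1+|x|)^{-5}$. Also $\int\varphi=1$. With $\eta=g^{1/3}(d_++g\ell)$, we deduce from~\eqref{eq:flat} that
\[
\int_{s>0}s\,\widehat G_0\big(\widehat G-\widehat G_0\big)\,dk=\int\varphi\,(G-G_0)\,dx-\varrho_*=d-\varrho_*+O(\eta).
\]

\smallskip
\noindent\textbf{Step 3: Expanding the square.} Subtract~\eqref{eq:freeeq} from~\eqref{eq:IR}, and use~\eqref{eq:flat} at $x=he_1$. This gives $\frac43(d-\varrho_*)+\frac23Q\le d+C\eta$, that is,
\[
\varrho_*\ge\frac d4+\frac Q2-Cg^{1/3}(d_++g\ell).
\]
If $d\ge g\ell$, the right side is at least $\frac15(d+g)$. If $d\le g\ell$, Proposition~\ref{prop:Q} shows that it is at least $\frac14(d+c'g\ell^{-6})$ for some $c'>0$, because $g^{4/3}\ell\ll g\ell^{-6}$. In view of~\eqref{eq:atom}, assertion (1) follows once the constant in $\rho_+$ is chosen small enough.
\end{proof}

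\begin{proof}[Proof of Corollary~\ref{cor:Tc}]
For $T\le1$ we have $\rho_0(T)\asymp T^{3/2}$ and $1\le T\rho_0'(T)/\rho_0(T)\le C$. Choose $\kappa$, depending on $\theta$, such that $\rho\le\kappa\rho_0(T)$ for $T\ge\theta T_0$. Since $\fa$ is bounded, there is $T_1\le1$ such that $g\le g_0$ for all $T\le T_1$ and all $U$. Take $\rho_1$ so small that $2T_0\le T_1$.

For $\theta T_0\le T\le2T_0$ we have $g\asymp\alpha$, and $\log(\rho_0(T)/\rho)$ is comparable to $\log(T/T_0)$. In this range both statements follow from Theorem~\ref{thm:main}. For $2T_0\le T\le T_1$ we have $\rho\le\rho_0(T)/2\le\rho_-$.
\end{proof}

\appendix
\section{Collision kernels}\label{app:kernels}

We prove Lemma~\ref{lem:kernels}. All bounds are uniform in $U$, so we may assume $U<\infty$. The decay constant in $q_t$ may decrease from line to line. We repeatedly use
\begin{equation}\label{eq:zeta}
\int q_t(z-y)\,q_t(z-y')\,dz\lesssim q_t(y-y'),\qquad\int_0^1q_t(y)\,dt\lesssim\zeta(y)\,e^{-c|y|}.
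\end{equation}
Splitting the time integral at $\tau/2$, these give $K^\tau\lesssim gV_2$.

\subsection{Two paths}
We begin in lattice units. Let $H_2$ be the two-body Hamiltonian, and let
\[
\nu(t,w)=U^2e^{-tH_2}(w,w;0,0),
\]
which is nonnegative and even in $w$. Summing over $w$ reduces $H_2$ to the rank-one perturbation $-2\Delta+U\1_0$. So the total mass of $\nu$ is $U^2W/(2+UW)=U-8\pi\fa$, by~\eqref{eq:scat}.

We claim that
\begin{equation}\label{eq:nu}
\nu(t,w)\le U^2e^{-(U+12)t}\1_{w=0}+C\fa^2(1+t)^{-3}e^{-c|w|/\sqrt{1+t}} .
\end{equation}
For $U\le1$, bound $e^{-tH_2}$ by the free kernel. For $U\ge1$, the first term accounts for pairs of paths that never jump. Any other pair begins and ends with a waiting time at a common site. Each of these has weight $e^{-(U+12)t'}dt'$, which absorbs one factor $U$. In between, we use the free kernel. This proves~\eqref{eq:nu}. For $t\ge\frac1{12}$, the first term of~\eqref{eq:nu} can be absorbed in the second.

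In thermal units, $\nu$ becomes $h$ times its image under $(t,w)\mapsto(h^2t,hw)$. Then~\eqref{eq:nu} gives
\begin{equation}\label{eq:numoments}
\int_{t\le1}(t+|w|^2)\,e^{c|w|}\,d\nu+\int_{t>1}d\nu\lesssim g^2,\qquad\nu(t,w)\lesssim g^2e^{-c|w|}\quad\text{for }\tfrac1{12}\le t\le1 .
\end{equation}
For $\xi=(t,z)$ put
\[
\mathsf A(\xi)=\1_{t\le\tau}\,p_{\tau-t}(x-z)\,p_{1-t}(x'-z),\qquad\mathsf A'(\xi)=\1_{t\ge0}\,p_t(z-y)\,p_t(z-y').
\]
By the second-order Duhamel formula, the double integral in~\eqref{eq:two} equals
\[
Uh\int\mathsf A\mathsf A'\,d\xi-\iint\mathsf A(\xi+\xi')\,\mathsf A'(\xi)\,d\xi\,\nu(d\xi').
\]
The total mass of $\nu$ is $Uh-g$, and $K^\tau=g\int\mathsf A\mathsf A'\,d\xi$. So the difference in~\eqref{eq:two} is
\[
\mathsf T(\mathsf A,\mathsf A')=\iint\big(\mathsf A(\xi)-\mathsf A(\xi+\xi')\big)\mathsf A'(\xi)\,d\xi\,\nu(d\xi').
\]

Using smooth cutoffs in time, write $\mathsf A=\mathsf A_1+\mathsf A_2$ and $\mathsf A'=\mathsf A'_1+\mathsf A'_2$, where
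\[
\mathsf A_1,\ \mathsf A_2,\ \mathsf A_1',\ \mathsf A_2'\quad\text{are supported in}\quad t\le\tfrac{2\tau}3,\ \ t\ge\tfrac\tau2,\ \ t\le\tfrac\tau3,\ \ t\ge\tfrac\tau6,
\]
respectively. By~\eqref{eq:heat}, the functions $\mathsf A_1$ and $\mathsf A_2'$ have bounded, exponentially decaying derivatives of first order in time and of second order in space.

Taylor's formula, the evenness of $\nu$ in $w$, and~\eqref{eq:numoments} give, for $0\le t\le\tau$,
\[
\Big|\int\big(\mathsf A_1(\xi)-\mathsf A_1(\xi+\xi')\big)\,\nu(d\xi')\Big|\lesssim g^2e^{-c|x-z|-c|x'-z|}.
\]
With~\eqref{eq:zeta}, this yields $|\mathsf T(\mathsf A_1,\mathsf A')|\lesssim g^2V_2$. After a change of variables, the same argument applies to $\mathsf T(\mathsf A_2,\mathsf A_2')$, with the difference acting on $\mathsf A_2'$. Finally, $\mathsf T(\mathsf A_2,\mathsf A_1')$ involves only time lags between $\frac1{12}$ and $1$. There the pointwise bound in~\eqref{eq:numoments}, together with~\eqref{eq:zeta}, gives $Cg^2V_2$. This proves~\eqref{eq:two}.

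\subsection{Three paths}
Let $\Psi(\omega_1)=\int f(\omega_1,\omega_2)\,\bW^{\tau_2}_{y_2x_2}(d\omega_2)$. By Cauchy--Schwarz in $\omega_1$, it suffices to prove
\begin{equation}\label{eq:Psi}
\|\Psi\|_{L^2(\bW^{\tau_1}_{y_1x_1})}\lesssim g\,V_2(x_1,x_2;y_1,y_2).
\end{equation}

Divide the common time interval $[0,\tau]$, where $\tau=\min(\tau_1,\tau_2)$, into $\lceil h^{-2}\rceil$ equal blocks. We label the blocks by their left ends $t$, and let $N_i(t)$ be the number of jumps of $\omega_i$ in a block. The interaction accumulated in a block is at most $U$, and it vanishes unless the paths meet there. Hence
\[
f(\omega_1,\omega_2)\lesssim\fa\sum_t\exp\Big(N_1(t)+N_2(t)-\frac{|\omega_1(t)-\omega_2(t)|}h\Big).
\]
A weight $e^{N_i}$ or $e^{2N_i}$ turns the transition kernel over one block into a bounded multiple of a heat kernel at a time of order $h^2$. It therefore does not affect the bound $p\lesssim q$. Integrating over $\omega_2$, we get
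\[
\Psi(\omega_1)\lesssim\fa h^3\sum_te^{N_1(t)}\,q_t\big(\omega_1(t)-y_2\big)\,q_{\tau_2-t}\big(x_2-\omega_1(t)\big).
\]
By Minkowski's inequality, the left side of~\eqref{eq:Psi} is at most
\[
Cg\,h^2\sum_t\Big(\int q_t(z-y_1)\,q_{\tau_1-t}(x_1-z)\,q_t(z-y_2)^2\,q_{\tau_2-t}(x_2-z)^2\,dz\Big)^{1/2}.
\]
Apart from a factor $Ce^{-c\diam}$, the square root is bounded as follows. For $t\le\tau/2$ it is at most $q_t(y_1-y_2)$. For $t\ge\tau/2$ it is at most $q_{\tau-t}(x_1-x_2)$ if $\tau_1=\tau_2$, and at most $(\tau-t+h^2)^{-3/4}$ otherwise. Summing over $t$ as in~\eqref{eq:zeta} proves~\eqref{eq:Psi}, and hence~\eqref{eq:three}. \qed

\end{document}
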